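\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\W}{\mathcal{W}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Torsion groups with undistorted orbits in median graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that an infinite finitely generated torsion group can act on a median graph, or equivalently on a CAT(0) cube complex with its $\ell^1$-metric, so that the orbit maps are quasi-isometric embeddings. The group can be chosen simple. It can also be chosen residually finite, with an orbit map whose biLipschitz constant is arbitrarily close to one. Moreover, every non-elementary cubulated hyperbolic group has an infinite residually finite torsion quotient with undistorted orbits in some median graph.
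\end{abstract}

\tableofcontents

\section{Introduction}

A finitely generated torsion group acting on a tree always has bounded orbits. This theorem of Serre remains true for finite-dimensional CAT(0) cube complexes \cite{Sageev,LV}, and even for median graphs with no infinite cube \cite{GLU}. It fails in the presence of infinite cubes, and a series of examples measure how badly. The first Grigorchuk group acts on a median graph with unbounded orbits (see \cite[Section 2.B]{Cornulier}), and so do some groups of finite exponent \cite{Osajda}. Grigorchuk's group even acts with finite vertex-stabilisers \cite{Schneeberger}, but Matte Bon, Nekrashevych and Zheng recently showed that none of its actions on median graphs is metrically proper \cite{MNZ}. The strongest positive result we know of was announced by Coulon and Guirardel in 2016 \cite{CG}: some non-amenable finitely generated torsion group acts properly on a CAT(0) cube complex.

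These results leave open whether torsion imposes any metric constraint at all. Say that a finitely generated group acts with \emph{undistorted orbits} if its orbit maps are quasi-isometric embeddings. Orbit maps being Lipschitz, this is the fastest possible rate of escape. Can it be achieved by an infinite group in which every element has finite order? Our main result gives a positive answer, with almost no loss in the constants.

\begin{thm}\label{thm:main}
For every $\varepsilon \in (0,1)$, there exist an infinite residually finite torsion group $Q$ generated by two elements, an action of $Q$ on a median graph $X$, and a vertex $o \in X$ such that
$$(1-\varepsilon)\, |g| \leq d_X(o,g \cdot o) \leq |g| \quad \text{for every } g \in Q,$$
where $|\cdot|$ is the word length with respect to the two generators.
\end{thm}

The existence of a proper action of a torsion group should be credited to \cite{CG}. What is new here, as far as we know, is the linear lower bound, together with the two variations below. In the first one, the free group of rank two is replaced with an arbitrary cubulated hyperbolic group.

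\begin{thm}\label{thm:quotient}
Every non-elementary hyperbolic group acting geometrically on a median graph has an infinite residually finite torsion quotient which acts on a median graph with undistorted orbits.
\end{thm}

\begin{thm}\label{thm:simple}
There exists an infinite finitely generated simple torsion group which acts on a median graph with undistorted orbits.
\end{thm}

The construction also provides affine actions on Banach spaces.

\begin{cor}\label{cor:lp}
For every $p \in [1,\infty)$, the group $Q$ from Theorem \ref{thm:main} acts by affine isometries on an $\ell^p$-space so that $(1-\varepsilon)|g| \leq \|g \cdot 0\|_p^p \leq |g|$ for every $g\in Q$. In particular, $Q$ admits an equivariant biLipschitz embedding into $\ell^1$.
\end{cor}

Our groups are limits of hyperbolic groups, obtained by killing a large power of one element at a time, as in \cite{Gromov,Olshanskii,Delzant}. At each step, we carry a system of walls to the quotient by gluing together the walls which are antipodal along the new relation. This gluing comes from Wise's cubulation of small cancellation groups \cite{Wise} and from his cubical small cancellation theory \cite{WiseBook}; it was applied to infinite $C'(1/6)$ presentations by Arzhantseva and Osajda \cite{AO}. The point of the article is to control what the gluing costs. Along a geodesic of the quotient, walls can only cancel near the endpoints of a subsegment which follows almost exactly half of the new relation. The number of walls near such an endpoint does not depend on the power being killed, while the length of the subsegment does. So each step costs an arbitrarily small proportion of the length, and the losses can be made summable.

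Section \ref{section:prelim} introduces wall systems and collects the hyperbolic geometry we need. Section \ref{section:power} contains the inductive step, and the statements above are deduced in Section \ref{section:applications}. Two lemmas which only serve for Theorem \ref{thm:simple} are proved in an appendix.

\section{Walls and projections}\label{section:prelim}

\noindent
Every group comes with a finite generating set and the associated word metric $d$. A quotient is always endowed with the image of the generating set. Geodesics are thought of as sequences of vertices in the Cayley graph.

\subsection{Wall systems}

\noindent
We use the following variant of Haglund and Paulin's spaces with walls \cite{HP}, in which $\sd$ denotes the symmetric difference.

\begin{definition}
A \emph{wall system} on a group $G$ is the data of a $G$-set $\W$ of \emph{walls}, a non-empty \emph{carrier} $N(W) \subset G$ for every $W \in \W$, and a finite set $\W(x,y) \subset \W$ of walls \emph{separating} $x$ and $y$ for all $x,y \in G$, such that:
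\begin{description}
\item[(W1)] $\W(x,z)=\W(x,y) \sd \W(y,z)$ for all $x,y,z \in G$;
\item[(W2)] $\W(gx,gy)=g\W(x,y)$ and $N(gW)=gN(W)$ for every $g \in G$;
\item[(W3)] if $W$ separates two adjacent vertices, then both belong to $N(W)$;
\item[(W4)] each vertex belongs to the carriers of only finitely many walls.
\end{description}
We set $d_\W(x,y)=\# \W(x,y)$. The system is \emph{quasiconvex} if there exists $\kappa \geq 0$ such that every carrier is $\kappa$-quasiconvex.
\end{definition}

\noindent
If $W$ separates $x$ and $y$, then every path from $x$ to $y$ meets $N(W)$. By (W4), there are finitely many orbits of walls. Also by (W4), the walls $x^{-1}W$ with $x \in N(W)$ are finite in number, so $\mathrm{stab}(W)$ acts on $N(W)$ with finitely many orbits. Thus, in a quasiconvex wall system on a hyperbolic group, wall-stabilisers are quasiconvex.

\begin{ex}\label{ex:free}
The edges of the Cayley tree of a free group define a quasiconvex wall system, the carrier of an edge being its pair of endpoints. Here $d_\W=d$.
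\end{ex}

\begin{ex}\label{ex:cubulated}
Let a hyperbolic group $G$ act geometrically on a median graph with a base vertex $o$. Let $\W$ be the set of hyperplanes, let $\W(x,y)$ be the set of those separating $xo$ and $yo$, and let $N(W)$ be the set of $x\in G$ such that $xo$ lies within a fixed large distance of $W$. Neighbourhoods of hyperplanes are convex and the orbit map is a quasi-isometry. So this wall system is quasiconvex, and $d_\W \geq c\, d-c'$ for some $c>0$ and $c' \geq 0$.
\end{ex}

\noindent
The following standard construction produces our actions. It does not use the carriers.

\begin{lemma}\label{lem:median}
Let $\W$ be a $G$-set with a $G$-equivariant family of finite subsets $\W(x,y)$ satisfying \emph{(W1)}. Then $G$ acts on a median graph $X$, and by affine isometries on each $\ell^p(\W)$, so that $d_X(o,g \cdot o)=\|g \cdot 0\|_p^p=d_\W(1,g)$ for some vertex $o$ and every $g\in G$.
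\end{lemma}

\begin{proof}
The vertices of $X$ are the finite subsets of $\W$, two of them being adjacent when they differ by one element. This graph is median, the median of three sets consisting of the walls which belong to at least two of them. Since $\W(1,gh)=\W(1,g) \sd g\W(1,h)$, the formula $g \cdot A= gA \sd \W(1,g)$ defines an action. We take $o=\emptyset$. On $\ell^p(\W)$, we set $(g \cdot f)(W)=1-f(g^{-1}W)$ if $W \in \W(1,g)$ and $(g \cdot f)(W)=f(g^{-1}W)$ otherwise.
\end{proof}

\noindent
Given a map $\varphi$ and a finite subset $A$ of its domain, $\varphi_*A$ denotes the set of points having an odd number of preimages in $A$. This operation commutes with $\sd$, it is compatible with composition, and it does not increase cardinalities.

\subsection{Projections onto axes}\label{section:proj}

\noindent
Let $G$ be a hyperbolic group. An infinite-order element $w$ lies in a unique maximal virtually cyclic subgroup, namely
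$$E(w)=\{h \in G \mid hw^lh^{-1}=w^{\pm l} \text{ for some } l \geq 1\}.$$
Fix finitely many pairwise non-conjugate subgroups of this form, and let $\Y$ be the set of their left cosets, which we call \emph{axes}. For an axis $Y$ and a non-empty $A \subset G$, let $\pi_Y(A)$ be the set of all nearest-point projections of points of $A$ onto $Y$. The quantity
$$d_Y(A,B)=\diam \left( \pi_Y(A) \cup \pi_Y(B) \right)$$
satisfies the triangle inequality. The following properties are classical; see for instance \cite{BBF,DGO}.

\begin{fact}\label{fact:proj}
For every sufficiently large $\theta$, the axes are $\theta$-quasiconvex, and the following hold for all $x,y \in G$ and all distinct axes $Y,Z$.
\begin{description}
\item[(P1)] $d_Y(x,y) \leq d(x,y)+\theta$.
\item[(P2)] If $d_Y(x,y)>\theta$, then every geodesic from $x$ to $y$ passes within $\theta$ of every point of $\pi_Y(x) \cup \pi_Y(y)$, and $d(x,y) \geq d(x,Y)+d_Y(x,y)+d(y,Y)-\theta$.
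\item[(P3)] $\diam \pi_Y(Z) \leq \theta$.
\item[(P4)] \emph{(Behrstock's inequality)} $\min (d_Y(x,Z), d_Z(x,Y)) \leq \theta$.
\end{description}
\end{fact}

\noindent
From (P1), we get
\begin{equation}\label{eq:sets}
d_Y(A,B) \leq \diam \pi_Y(A)+\diam \pi_Y(B)+d(A,B)+\theta.
\end{equation}
We also need a familiar local-to-global consequence of (P4).

\begin{lemma}\label{lem:chain}
Let $Y_1, \ldots, Y_m$ be axes, $m\geq 0$, any two consecutive ones being distinct. Fix $x,y \in G$, and set $Y_0=\{x\}$ and $Y_{m+1}=\{y\}$. Assume that $d_{Y_i}(Y_{i-1},Y_{i+1})>4\theta$ for every $1 \leq i \leq m$. Then:
\begin{itemize}
\item[(i)] $d_{Y_i}(x,Y_{i-1}) \leq \theta$ and $d_{Y_i}(y,Y_{i+1}) \leq \theta$ for every $1 \leq i \leq m$;
\item[(ii)] for every axis $Z \notin \{Y_1, \ldots, Y_m\}$, there exists $0 \leq i \leq m$ such that $d_Z(x,y) \leq d_Z(Y_i,Y_{i+1})+2\theta$.
\end{itemize}
\end{lemma}

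\begin{proof}
The first inequality of (i) holds for $i=1$ by (P1). If it holds for some $i<m$, then $d_{Y_i}(x,Y_{i+1})>3\theta$, and (P4) gives $d_{Y_{i+1}}(x,Y_i) \leq \theta$. The second inequality is symmetric.

\medskip \noindent
By (i), we have $d_{Y_i}(x,y)>2\theta$ for $1 \leq i \leq m$, so $d_{Y_i}(x,Z)>\theta$ or $d_{Y_i}(y,Z)>\theta$. By (P4), $d_Z(x,Y_i) \leq \theta$ or $d_Z(y,Y_i) \leq \theta$. The former also holds for $i=0$, and the latter for $i=m+1$. So there is an index $i$ with $d_Z(x,Y_i) \leq \theta$ and $d_Z(y,Y_{i+1}) \leq \theta$, which proves (ii).
\end{proof}

\section{Killing a power}\label{section:power}

\subsection{The inductive step}

\noindent
Given a quotient $G \to \bar{G}$, written $x \mapsto \bar{x}$, we call a pair $(x,z)$ of elements of $G$ \emph{tight} if $d(x,z)=d(\bar{x},\bar{z})$. Every geodesic of $\bar{G}$ lifts to a geodesic with tight endpoints, and any two vertices of such a lift form a tight pair. This whole section is devoted to the following statement.

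\begin{thm}\label{thm:step}
Let $G$ be a non-elementary hyperbolic group with a quasiconvex wall system $\W$, let $w \in G$ have infinite order, and let $\varepsilon,R>0$. There exist a positive power $a$ of $w$ and an integer $e \geq 1$ such that, for every sufficiently large multiple $n$ of $e$, the quotient $\bar{G}=G/\langle\!\langle a^{2n} \rangle\!\rangle$ has the following properties.
\begin{itemize}
\item[(i)] $\bar{G}$ is non-elementary hyperbolic, and $G \to \bar{G}$ is injective on the ball of radius $R$.
\item[(ii)] There exist a quasiconvex wall system $\bar{\W}$ on $\bar{G}$ and an equivariant surjection $\varphi : \W \to \bar{\W}$ such that $\bar{\W}(\bar{x},\bar{y})=\varphi_* \W(x,y)$ for all $x,y \in G$.
\item[(iii)] $d_{\bar{\W}}(\bar{x},\bar{z}) \geq d_\W(x,z)-\varepsilon\, d(x,z)$ for every tight pair $(x,z)$.
\end{itemize}
If $E(w)=\langle w \rangle$ and no non-trivial power of $w$ fixes a wall, one can take $a=w$ and $e=1$.
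\end{thm}

\noindent
Set $E=E(w)$, and let $a$ be the smallest positive power of $w$ generating a normal subgroup of $E$. Our axes are the left cosets of $E$. For $Y=gE$, the element $a_Y=gag^{-1}$ is well defined up to inversion, and it acts cocompactly on $Y$. Let $\tau>0$ be the stable translation length of $a$. We fix $\theta$ large enough so that Fact \ref{fact:proj} holds and so that, for every axis $Y$ and all $p,q \in Y$,
\begin{equation}\label{eq:axis}
|j|\tau \leq d(p,a_Y^jp) \leq |j|\tau+\theta \ \text{ for every } j \in \mathbb{Z}, \qquad d(q,\langle a_Y \rangle p) \leq \theta.
\end{equation}
Let $K$ be the normal closure of $a^{2n}$. It is generated by the elements $a_Y^{2n}$. Here is all that we need from small cancellation theory.

\begin{thm}[\cite{Olshanskii,Delzant}]\label{thm:SC}
For every sufficiently large $n$, the group $G/K$ is non-elementary hyperbolic, and, for all $x \in G$ and $k \in K \setminus \{1\}$, there exists an axis $Y$ such that $d_Y(x,kx) \geq \frac{3}{2} n\tau$.
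\end{thm}

\noindent
The second assertion is a weak form of Greendlinger's lemma for hyperbolic groups; see \cite[Lemmas 4.1 and 6.6]{Olshanskii}, and also \cite{Osin,DGO}. In its usual form, this lemma states that, for every $\mu>0$ and every large $n$, a geodesic from $x$ to $kx$ passes close to the two endpoints of a path labelled by a proportion at least $1-\mu$ of the relator, with a closeness constant independent of $n$. Such a path follows an axis, and the whole relator translates this axis by $2n\tau$.

\medskip \noindent
By (P1), the non-trivial elements of $K$ have length at least $\frac32 n\tau-\theta$. So assertion (i) of Theorem \ref{thm:step} holds. In the rest of the section, $n$ is assumed to be large compared to the constants $\theta,\alpha,\beta,\lambda,C,B$, none of which depends on $n$.

\begin{lemma}\label{lem:shorten}
If $d_Y(x,z)>n\tau+4\theta$, then $d(x,rz)<d(x,z)$ for some $r \in \{a_Y^{\pm 2n}\}$. Consequently, a tight pair $(x,z)$ satisfies $d_Y(x,z) \leq n\tau+4\theta$ for every axis $Y$.
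\end{lemma}

\begin{proof}
Set $L=d_Y(x,z)$, and fix $p \in \pi_Y(x)$ and $q \in \pi_Y(z)$, so that $L-2\theta \leq d(p,q) \leq L$. Up to inverting $a_Y$, there is some $j \geq 0$ with $d(q,a_Y^jp) \leq \theta$. By \eqref{eq:axis}, we have $L-4\theta \leq j\tau \leq L+\theta$. For $r=a_Y^{-2n}$, we get
$$d(p,rq) \leq |j-2n|\tau+2\theta \leq \max (L-2n\tau+3\theta,\ 2n\tau-L+6\theta)<L-\theta.$$
Hence $d(x,rz) \leq d(x,Y)+d(p,rq)+d(z,Y)<d(x,z)$ according to (P2).
\end{proof}

\subsection{Gluing walls}

\noindent
Let $\kappa$ be a quasiconvexity constant for the carriers, and set $\alpha=\theta+\kappa$.

\begin{definition}
A wall $W$ is \emph{attached} to an axis $Y$ if $d(N(W),Y) \leq \alpha$.
\end{definition}

\noindent
Since $Y$ is $\theta$-quasiconvex, a wall separating two points of $Y$ is attached to $Y$. By (P2), a wall which is not attached to $Y$ satisfies $\diam \pi_Y(N(W)) \leq \theta$.

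\begin{lemma}\label{lem:dichotomy}
There exist $\beta \geq \theta$ and $e \geq 1$ such that, for every wall $W$ and every axis $Y$, we have $\diam \pi_Y(N(W)) \leq \beta$ or $a_Y^eW=W$. If no non-trivial power of $w$ fixes a wall, then the first alternative always holds, and we take $e=1$.
\end{lemma}

\begin{proof}
We may assume that $Y=E$ and that $W$ is attached to $E$. By (W4), such walls fall into finitely many $\langle a \rangle$-orbits. So it suffices to show that $W$ is fixed by a non-trivial power of $a$ when $\pi_E(N(W))$ is unbounded. In this case, (P2) shows that infinitely many points of $E$ lie within $\alpha$ of $N(W)$. So the carrier of $a^jW$ meets a fixed ball for infinitely many $j$, and two of these walls coincide by (W4).
\end{proof}

\noindent
From now on, $n$ is a multiple of $e$. Set $R_Y=\langle a_Y^n \rangle$, and let $\sim$ be the equivalence relation on $\W$ generated by
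$$W \sim rW \quad \text{whenever $W$ is attached to $Y$ and $r \in R_Y$.}$$
This relation is $G$-invariant. Set $\lambda=\alpha+\beta+2\theta$ and $C=2\lambda+2\theta$. The next lemma describes the geometry of an equivalence class.

\begin{lemma}\label{lem:class}
Let $W \sim W'$ be two walls, and let $x \in N(W)$ and $y \in N(W')$.
\begin{itemize}
\item[(a)] If an axis $Z$ satisfies $d_Z(x,y)>C$, then $R_Z$ stabilises the $\sim$-class of $W$.
\item[(b)] If $W \neq W'$, then $W$ is attached to an axis $Y$ such that $\diam \pi_Y(N(W)) \leq \beta$ and $d_Y(x,y) \geq n\tau-C$.
\item[(c)] Every geodesic from $x$ to $y$ stays within distance $\kappa_n$ of $\bigcup_{V \sim W} N(V)$, where $\kappa_n$ may depend on $n$ but not on $W,W',x,y$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a sequence $W=W_0, \ldots, W_m=W'$ of minimal length such that, for every $1\leq i\leq m$, the wall $W_{i-1}$ is attached to an axis $Y_i$ and $W_i=r_iW_{i-1}$ for some $r_i \in R_{Y_i}$. Write $N_i=N(W_i)$, $Y_0=\{x\}$ and $Y_{m+1}=\{y\}$. For every $0 \leq i \leq m$, both $Y_i$ and $Y_{i+1}$ are at distance at most $\alpha$ from $N_i$.

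\medskip \noindent
By minimality, consecutive axes are distinct and $W_i \neq W_{i-1}$. As $r_i$ is a power of $a_{Y_i}^e$, Lemma \ref{lem:dichotomy} shows that $N_{i-1}$ and $N_i=r_iN_{i-1}$ have projections onto $Y_i$ of diameter at most $\beta$. From \eqref{eq:sets} and \eqref{eq:axis}, we deduce that
$$d_{Y_i}(Y_{i-1},N_{i-1}) \leq \lambda, \qquad d_{Y_i}(Y_{i+1},N_i) \leq \lambda, \qquad d_{Y_i}(N_{i-1},N_i) \geq n\tau.$$
So $d_{Y_i}(Y_{i-1},Y_{i+1}) \geq n\tau-2\lambda>4\theta$, and Lemma \ref{lem:chain} applies. Its first assertion yields
\begin{equation}\label{eq:class}
d_{Y_i}(x,N_{i-1}) \leq \lambda+\theta, \qquad d_{Y_i}(y,N_i) \leq \lambda+\theta, \qquad d_{Y_i}(x,y) \geq n\tau-C
\end{equation}
for every $1 \leq i \leq m$. Taking $Y=Y_1$ proves (b).

\medskip \noindent
If none of the $W_i$ is attached to an axis $Z$, then $Z$ is none of the $Y_i$, and each $\pi_Z(N_i)$ has diameter at most $\theta$. So $d_Z(Y_i,Y_{i+1}) \leq d_Z(Y_i,N_i)+d_Z(N_i,Y_{i+1}) \leq 2\lambda$ for every $0\leq i\leq m$, and Lemma \ref{lem:chain}(ii) gives $d_Z(x,y) \leq C$. Therefore, under the assumption of (a), some $W_i$ is attached to $Z$. Then $rW_i \sim W_i$ for every $r \in R_Z$, and (a) follows from the invariance of $\sim$.

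\medskip \noindent
Finally, let $\gamma$ be a geodesic from $x$ to $y$. By \eqref{eq:class} and (P2), it contains vertices $p_i$ and $q_i$ within $\theta$ of $\pi_{Y_i}(x)$ and $\pi_{Y_i}(y)$ respectively. By \eqref{eq:class} again, $p_i$ is within $\alpha+\lambda+2\theta$ of $N_{i-1}$, and $q_i$ is within the same distance of $N_i$. The subsegments joining consecutive terms of the list $x,p_1,q_1, \ldots, p_m,q_m,y$ cover $\gamma$. Each of them has its endpoints uniformly close to one of the quasiconvex sets $N_i$ or $Y_i$, so it stays uniformly close to this set. Moreover, every point of $Y_i$ is within $n\tau+\alpha+2\theta$ of some $N(rW_i)$ with $r \in R_{Y_i}$. This proves (c).
\end{proof}

\subsection{Walls in the quotient}

\noindent
Write $W \approx W'$ if $W \sim kW'$ for some $k \in K$. This is a $G$-invariant equivalence relation. Let $\bar{\W}$ be the set of its classes, on which $\bar{G}$ acts, and let $\varphi : \W \to \bar{\W}$ be the quotient map. The carrier of a class is defined as the image in $\bar{G}$ of the union of the carriers of its members.

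\begin{lemma}\label{lem:descend}
The formula $\bar{\W}(\bar{x},\bar{y})=\varphi_*\W(x,y)$ defines a wall system on $\bar{G}$.
\end{lemma}

\begin{proof}
To see that the formula makes sense, we have to check that $\varphi_*\W(x,kx)=\emptyset$ for all $x \in G$ and $k \in K$. The map $\varphi$ is $K$-invariant, so the equality
$$\W(y,ky)=\W(x,y) \sd \W(x,kx) \sd k\W(x,y)$$
shows that $\varphi_*\W(x,kx)$ does not depend on $x$. By (W1), it is then additive in $k$. So we may assume that $k=r^2$ with $r=a_Y^n$, and that $x \in Y$. Every wall $W \in \W(x,rx)$ is attached to $Y$, hence $\varphi(rW)=\varphi(W)$. Therefore
$$\varphi_*\W(x,r^2x)=\varphi_*\W(x,rx) \sd \varphi_*\left(r\W(x,rx)\right)=\emptyset.$$
Conditions (W1) and (W2) are immediate, and (W3) follows by lifting edges. Since classes are $K$-invariant, a class whose carrier contains $\bar{x}$ has a member whose carrier contains $x$. This gives (W4).
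\end{proof}

\noindent
Our key lemma states that, along a geodesic of the quotient, the relation $\approx$ identifies no more walls than $\sim$ does.

\begin{lemma}\label{lem:lift}
Let $(x,z)$ be a tight pair, and let $W,W'$ be two walls with $x \in N(W)$ and $z \in N(W')$. If $W \approx W'$, then $W \sim W'$.
\end{lemma}

\begin{proof}
Among the elements $k \in K$ satisfying $W \sim kW'$, choose one which minimises $d(z,kz)$. Assume that $k \neq 1$. Theorem \ref{thm:SC} provides an axis $Y$ with $d_Y(z,kz) \geq \frac32 n\tau$. Because $(x,z)$ is tight, Lemma \ref{lem:shorten} implies that
$$d_Y(x,kz) \geq \tfrac12 n\tau-4\theta>C.$$
We have $kz \in N(kW')$, so Lemma \ref{lem:class}(a) shows that $R_Y$ stabilises the $\sim$-class of $W$. On the other hand, Lemma \ref{lem:shorten} gives $r \in \{a_Y^{\pm 2n}\} \subset K \cap R_Y$ with $d(z,rkz)<d(z,kz)$. As $W \sim rkW'$, this contradicts the choice of $k$.
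\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}.]
We have already proved (i). For (ii), only quasiconvexity remains to be checked. A geodesic of $\bar{G}$ between two points of a carrier lifts to a geodesic with tight endpoints $x \in N(W)$ and $z \in N(W')$, where $W$ and $W'$ belong to the corresponding class. Lemma \ref{lem:lift} gives $W \sim W'$, and Lemma \ref{lem:class}(c) shows that the carrier is $\kappa_n$-quasiconvex.

\medskip \noindent
Let us prove (iii). Fix a tight pair $(x,z)$ and a geodesic $\gamma$ from $x$ to $z$. Call a wall of $\W(x,z)$ \emph{bad} if it is $\approx$-equivalent to another wall of $\W(x,z)$. The remaining walls of $\W(x,z)$ are sent injectively into $\varphi_*\W(x,z)$. So it is enough to show that there are at most $\varepsilon\, d(x,z)$ bad walls.

\medskip \noindent
For an axis $Y$, let $I_Y$ be the smallest subsegment of $\gamma$ containing all the vertices of $\gamma$ within $\theta$ of $Y$. If it is non-empty, its endpoints form a tight pair, so its length is at most $n\tau+6\theta$ by Lemma \ref{lem:shorten}. Call $Y$ \emph{long} if $I_Y$ has length at least $n\tau/2$.

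\begin{claim}\label{claim:bad}
The carrier of a bad wall is within $\alpha+\beta+C+11\theta$ of an endpoint of $I_Y$ for some long axis $Y$.
\end{claim}

\noindent
Let $W \approx W'$ be two distinct walls of $\W(x,z)$. Fix $b \in \gamma \cap N(W)$ and $b' \in \gamma \cap N(W')$. The pair $(b,b')$ is tight, so $W \sim W'$ by Lemma \ref{lem:lift}. Let $Y$ be the axis given by Lemma \ref{lem:class}(b) for the points $b,b'$, and fix $p \in \pi_Y(b)$ and $p' \in \pi_Y(b')$. By (P2), $\gamma$ contains two vertices $q,q'$ within $\theta$ of $p,p'$ respectively. They belong to $I_Y$, and
$$d(q,q') \geq d_Y(b,b')-4\theta \geq n\tau-C-4\theta.$$
So $Y$ is long. Comparing with the upper bound on the length of $I_Y$, we see that $q$ is within $C+10\theta$ of an endpoint of $I_Y$. Finally, $W$ is attached to $Y$, and $\pi_Y(N(W))$ contains $p$ and has diameter at most $\beta$. Hence $d(N(W),p) \leq \alpha+\beta$, and the claim follows.

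\begin{claim}\label{claim:long}
There are at most $4d(x,z)/(n\tau)$ long axes.
\end{claim}

\noindent
By quasiconvexity, $I_Y$ lies in a neighbourhood of $Y$ whose radius does not depend on $n$. By (P1) and (P3), the length of $I_Y \cap I_Z$ for $Y \neq Z$ is then bounded independently of $n$, so it is less than $n\tau/4$. Consequently, as $Y$ ranges over the long axes, the initial vertices of the $I_Y$ are pairwise more than $n\tau/4$ apart. Each of them is at distance at least $n\tau/2$ from $z$, which proves the claim.

\medskip \noindent
Let $B$ be the number of walls of $\W$ whose carriers meet a given ball of radius $\alpha+\beta+C+11\theta$. It is finite by (W4), and independent of $n$. By Claims \ref{claim:bad} and \ref{claim:long}, there are at most $8B\, d(x,z)/(n\tau)$ bad walls. So (iii) holds once $n \geq 8B/(\varepsilon \tau)$.

\medskip \noindent
The last sentence of the theorem follows from the choice of $a$ and from Lemma \ref{lem:dichotomy}.
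\end{proof}

\section{Applications}\label{section:applications}

\subsection{Passing to the limit}

\noindent
We now iterate Theorem \ref{thm:step}.

\begin{prop}\label{prop:limit}
Let $G_0$ be a non-elementary hyperbolic group with a quasiconvex wall system $\W_0$ satisfying $d_{\W_0} \geq c\, d-c'$, and let $0<\varepsilon<c$. For every $i \geq 1$, assume that $(G_i,\W_i)$ either equals $(G_{i-1},\W_{i-1})$ or is obtained from it by Theorem \ref{thm:step}, with error at most $2^{-i}\varepsilon$ and radius at least $i$. Then the direct limit $Q$ of the $G_i$ is infinite, and there is a $Q$-set $\W_\infty$ as in Lemma \ref{lem:median} such that
$$(c-\varepsilon)|g|-c' \leq d_{\W_\infty}(1,g) \leq d_{\W_0}(1,\tilde{g})$$
for every $g \in Q$ and every lift $\tilde{g} \in G_0$ of $g$.
\end{prop}

\begin{proof}
The ball of radius $i$ in the infinite group $G_{i-1}$ embeds into all the subsequent quotients, so $Q$ is infinite. Every pair in $G_i$ has a tight lift in $G_{i-1}$. So Theorem \ref{thm:step}(iii) gives by induction
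$$d_{\W_i} \geq \left(c-(1-2^{-i})\varepsilon \right) d-c' \quad \text{on } G_i.$$
Let $\W_\infty$ be the direct limit of the sets $\W_i$, on which $Q$ acts, and let $\psi : \W_0 \to \W_\infty$ be the natural map. For $x,y \in G_0$, the set $\psi_*\W_0(x,y)$ only depends on the images of $x,y$ in any given $G_i$, and hence only on their images in $Q$. We take it as the set of walls separating these images. Equivariance, (W1) and the upper bound are clear.

\medskip \noindent
Given $\tilde{g}\in G_0$, the finitely many identifications made by $\psi$ in $\W_0(1,\tilde{g})$ all occur at some finite stage. Similarly, the length of the image of $\tilde{g}$ in $G_i$ equals $|g|$ for large $i$. So the lower bound passes to the limit.
\end{proof}

\subsection{Residually finite examples}

\begin{lemma}\label{lem:RF}
A hyperbolic group with a quasiconvex wall system $\W$ such that $d_\W(1,\cdot)$ is proper is residually finite.
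\end{lemma}

\begin{proof}
Discard the walls which separate no pair. By (W1), each remaining wall $W$ partitions the group into two halfspaces. By (W3) and (W4), each partition arises from boundedly many walls. The quasiconvex subgroup $\mathrm{stab}(W)$ preserves the partition and acts cocompactly on its frontier, and there are finitely many orbits of walls. So the group acts cocompactly on the dual CAT(0) cube complex \cite{SageevQC,HW}. The action is proper because $d_\W(1,\cdot)$ is. By Agol's theorem \cite{Agol}, the group is virtually special, and in particular residually finite.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:quotient} and of Corollary \ref{cor:lp}.]
Start from the pair $(G_0,\W_0)$ given by Example \ref{ex:cubulated}, and enumerate the elements $g_1,g_2, \ldots$ of $G_0$. We construct a sequence as in Proposition \ref{prop:limit}, together with finite quotients $F_1,F_2, \ldots$ of $G_0$.

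\medskip \noindent
Assume that $(G_{i-1},\W_{i-1})$ is defined and that the maps onto $F_1, \ldots, F_{i-1}$ factor through $G_{i-1}$. By Lemma \ref{lem:RF}, there is a finite quotient $G_{i-1}\to F_i$ which is injective on the ball of radius $i$. If $g_i$ has finite order in $G_{i-1}$, we keep the same pair. Otherwise, we apply Theorem \ref{thm:step} to the image of $g_i$, with $n$ divisible by $|F_1| \cdots |F_i|$. In both cases, $g_i$ has finite order in $G_i$ and the maps onto $F_1, \ldots, F_i$ factor through $G_i$.

\medskip \noindent
The limit $Q$ is an infinite torsion group. It is residually finite, because a non-trivial element of length at most $i$ survives in $F_i$. Proposition \ref{prop:limit} and Lemma \ref{lem:median} provide an action on a median graph with undistorted orbits, which proves Theorem \ref{thm:quotient}. If we start instead from Example \ref{ex:free} in rank two, then $c=1$, $c'=0$ and $d_{\W_0}(1,\tilde{g})=|g|$ for a shortest lift $\tilde{g}$. This gives Theorem \ref{thm:main} and Corollary \ref{cor:lp}.
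\end{proof}

\subsection{Simple examples}

\noindent
To remove normal subgroups, we impose relations with coprime values of $n$ on elements of a given coset. This requires the last sentence of Theorem \ref{thm:step}, which is made available by the following two lemmas. They are proved in the appendix.

\begin{lemma}\label{lem:radical}
In Theorem \ref{thm:step}, if $G$ has no non-trivial finite normal subgroup, then neither does $\bar{G}$ for $n$ sufficiently large.
\end{lemma}

\begin{lemma}\label{lem:generic}
Let $G$ be a non-elementary hyperbolic group with no non-trivial finite normal subgroup, endowed with a quasiconvex wall system in which every wall has an infinite orbit. For every normal subgroup $M \neq \{1\}$ and every $s \in G$, the coset $sM$ contains an infinite-order element $w$ such that $E(w)=\langle w \rangle$ and no non-trivial power of $w$ fixes a wall.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:simple}.]
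Start from Example \ref{ex:free} in rank two. We apply Theorem \ref{thm:step} repeatedly, using error $2^{-i-1}$ and radius $i$ the $i$th time. By Lemma \ref{lem:radical}, we can arrange that none of the groups obtained has a non-trivial finite normal subgroup. Before each step, we delete the walls having a finite orbit. There are finitely many of them, so this only changes the additive constant in the lower bound on $d_\W$. The number of orbits of walls is finite and never increases, so deletions happen finitely many times. Thus, Proposition \ref{prop:limit} applies to a tail of our sequence.

\medskip \noindent
Enumerate the pairs $(s,t) \in G_0 \times G_0$, and treat each of them as follows. First, if $s$ has infinite order in the current group, we kill one of its powers. Next, if $t$ is non-trivial in the current group, Lemma \ref{lem:generic} provides an element $w_1 \in s \langle\!\langle t \rangle\!\rangle$, and we kill $w_1^{2n_1}$ for some large $n_1$. If $t$ is still non-trivial, the lemma provides an element $w_2 \in s \langle\!\langle t \rangle\!\rangle$ in the new group, and we kill $w_2^{2n_2}$. As every large integer is allowed here, we choose $n_2$ coprime to $n_1$.

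\medskip \noindent
The limit $Q$ is an infinite torsion group acting on a median graph with undistorted orbits. If $t$ is non-trivial in $Q$, then $s^{2n_1}$ and $s^{2n_2}$ belong to its normal closure, and so does $s^2$. Hence every non-trivial normal subgroup of $Q$ contains the subgroup $H$ generated by the squares. This subgroup has index at most four. So it is infinite, finitely generated, and undistorted in $Q$.

\medskip \noindent
Let $L$ be a maximal proper normal subgroup of $H$, and let $L_1, \ldots, L_m$ be its distinct conjugates in $Q$. Their intersection is normal in $Q$ and does not contain $H$, so it is trivial. The simple groups $H/L_j$ are pairwise isomorphic and $H$ embeds into their product, so they are infinite, and in particular non-abelian. As the $L_j$ are distinct, it follows that $H \simeq H/L_1 \times \cdots \times H/L_m$. Any of these factors is a retract of $H$, so it is finitely generated and undistorted in $Q$. The restriction of the action of $Q$ to this factor proves the theorem.
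\end{proof}

\begin{remark}
The integer $n$ in Theorem \ref{thm:step} must be large compared to constants which depend on all the previous steps. So our construction gives no bound on the orders of the elements. It gives no amenable example either.
\end{remark}

\begin{question}
Can an infinite finitely generated torsion group with undistorted orbits in a median graph have finite exponent? Can it be amenable?
\end{question}

\appendix

\section{Two lemmas on hyperbolic groups}

\noindent
The proofs of Lemmas \ref{lem:radical} and \ref{lem:generic} use two known results.

\begin{fact}[{\cite[Section 3]{Olshanskii}; see also \cite[Lemma 2.3]{Osin}}]\label{fact:suitable}
A non-elementary subgroup $M$ of a hyperbolic group normalises a largest finite subgroup. If the latter is trivial, then $M$ contains infinitely many infinite-order elements $u$ with $E(u)=\langle u \rangle$ such that these subgroups are pairwise non-conjugate.
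\end{fact}

\begin{fact}[{\cite[Proposition 1]{Minasyan}}]\label{fact:avoid}
Let $H_1, \ldots, H_m$ be quasiconvex subgroups of a hyperbolic group, and let $M$ be a subgroup whose intersection with any conjugate of any $H_j$ has infinite index in $M$. Then $M$ contains an infinite-order element none of whose non-trivial powers is conjugate into some $H_j$.
\end{fact}

\begin{proof}[Proof of Lemma \ref{lem:radical}.]
We keep the notation of Section \ref{section:power}. By Fact \ref{fact:suitable}, there is an infinite-order element $u$ such that $E(u)=\langle u \rangle$ is not conjugate to $E$. By (P3), applied to the cosets of $E$ and $\langle u \rangle$, the projections of the cosets of $\langle u \rangle$ onto our axes have diameters bounded by a constant $\beta'$. Take $n$ so large that $n\tau+5\theta+2\beta'<\frac32 n\tau$. Theorem \ref{thm:SC} then shows that $\bar{u}$ has infinite order.

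\medskip \noindent
Let $\bar{f}$ belong to a finite normal subgroup of $\bar{G}$, and choose its lift $f$ so that $(1,f)$ is tight. There are arbitrarily large $j$ for which $\bar{u}^j$ commutes with $\bar{f}$. For every axis $Y$, we have
$$d_Y(u^jf,fu^j) \leq d_Y(u^jf,u^j)+d_Y(1,f)+2\beta'.$$
By (P2), the axes satisfying $d_Y(1,f)>\theta$ form a finite set $\mathcal{F}$. Those satisfying $d_Y(u^jf,u^j)>\theta$ form the set $u^j\mathcal{F}$. No non-trivial power of $u$ stabilises an axis, so these two sets are disjoint for large $j$. By Lemma \ref{lem:shorten}, the right-hand side above is then at most $n\tau+5\theta+2\beta'$ for every $Y$. As $u^jf$ and $fu^j$ have the same image in $\bar{G}$, Theorem \ref{thm:SC} forces $u^jf=fu^j$. Hence $f \in E(u)=\langle u \rangle$. Since $\bar{f}$ has finite order, $f=1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:generic}.]
The normal subgroup $M$ is infinite, so its limit set is the whole boundary of $G$. The largest finite subgroup it normalises is normal in $G$, hence trivial. Wall-stabilisers are quasiconvex of infinite index, so their limit sets are proper, and none of them contains a finite-index subgroup of $M$. Fact \ref{fact:avoid} gives an infinite-order element $v \in M$ none of whose non-trivial powers fixes a wall. Fact \ref{fact:suitable} gives $u \in M$ such that $U=E(u)=\langle u \rangle$ is not conjugate to $V=E(v)$.

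\medskip \noindent
In this proof, the axes are the cosets of $U$ and $V$, and $\theta$ is the corresponding constant from Fact \ref{fact:proj}. By Lemma \ref{lem:dichotomy} applied to $v$, the projections of the carriers onto the cosets of $V$ have diameters bounded by a constant $\beta$. We claim that $w=sv^ku^k\in sM$ works for large $k$.

\medskip \noindent
Given $l \geq 1$, consider the sequence formed by the point $w^{-l}$, followed by the axes
$$w^isV, \quad w^isv^kU=w^{i+1}U \qquad (-l \leq i<l),$$
and by the point $w^l$. Consecutive terms are distinct and at distance at most $|s|$. The two neighbours of $w^isV$ project onto it uniformly close to $w^is$ and $w^isv^k$. The two neighbours of $w^{i+1}U$ project onto it uniformly close to $w^isv^k$ and $w^{i+1}$. So Lemma \ref{lem:chain} applies for large $k$, and it provides a constant $C_0$, independent of $k$ and $l$, such that $d_Z(w^{-l},w^l)$ is
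\begin{itemize}
\item within $C_0$ of $|v^k|$ if $Z$ is a coset of $V$ in the sequence;
\item within $C_0$ of $|u^k|$ if $Z$ is a coset of $U$ in the sequence;
\item at most $C_0$ for every other axis $Z$.
\end{itemize}
Fix such a $k$ with $|u^k|,|v^k|>2C_0+2\theta+\beta$. Then $w^{-l} \neq w^l$ for every $l\geq 1$, so $w$ has infinite order. For each axis $Z$, the quantity $d_Z(w^{-l},w^l)$ is bounded independently of $l$, so no non-trivial power of $w$ stabilises an axis. Only finitely many axes meet a given ball, hence $d(w^{\pm l},Z) \to \infty$ as $l \to \infty$. By (P2), for any fixed $h \in G$ and any fixed axis $Z$,
\begin{equation}\label{eq:stable}
\left| d_Z(w^{-l}h,w^lh)-d_Z(w^{-l},w^l) \right| \leq 2\theta \quad \text{for all large } l.
\end{equation}

\noindent
Suppose that a non-trivial power of $w$ fixes a wall $W$, and pick $h \in N(W)$. Then $w^{\pm l}h \in N(W)$ for arbitrarily large $l$. Applying \eqref{eq:stable} to $Z=sV$, we find that $\diam \pi_Z(N(W)) \geq |v^k|-C_0-2\theta>\beta$, a contradiction.

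\medskip \noindent
Finally, let $h \in E(w)$. For arbitrarily large $l$, we have $\{hw^{-l},hw^l\}=\{w^{-l}h,w^lh\}$, so \eqref{eq:stable} gives
$$d_{hU}(w^{-l},w^l) \geq d_U(w^{-l},w^l)-2\theta>C_0.$$
Therefore $hU=w^iU$ for some $i$, that is, $w^{-i}h \in U \cap E(w)$. This intersection is trivial: otherwise it would be infinite, and a non-trivial power of $w$ would stabilise the axis $U$. Thus $h \in \langle w \rangle$.
\end{proof}

\end{document}
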